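\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the genealogy of a branching random walk\\ at and below the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a nonlattice branching random walk with finite mean offspring number under the A\"{\i}d\'ekon--Chen conditions, and prove the Derrida--Mottishaw conjecture on the leading finite-size correction to its overlap distribution. Two individuals drawn from the Gibbs measure of generation $n$ at inverse temperature $\beta>1$ have their most recent common ancestor in generation $k$ with probability asymptotic to $\beta^{-1}(2\pi\sigma^2)^{-1/2}(n/(k(n-k)))^{3/2}$ whenever $k$ and $n-k$ are large. We also find the corresponding formulae at the critical temperature, in the window just below it, and at zero temperature. For samples of any size, ancestral lines merge at the Bolthausen--Sznitman rates. Finally, the lowest pair of individuals with intermediate overlap sits at height $2\log n$, with a randomly shifted Gumbel limit. The main tool is a local limit theorem for a softly killed random walk. Its constant is computed from the tail of the derivative martingale limit.
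\end{abstract}

\section{Introduction: a branching random walk and its Gibbs measures}

A branching random walk (BRW) is driven by a point process $\sum_{i=1}^N\delta_{X_i}$ on $\R$. Generation $0$ consists of one individual at the origin. Every individual, independently of the others, begets children whose displacements form a copy of this point process. We write $|u|$ for the generation of $u$, $S(u)$ for its position, and $u\wedge v$ for the most recent common ancestor (MRCA) of $u$ and $v$. The first $n$ generations generate the $\sigma$-algebra $\cF_n$.

Let $W_1:=\sum_ie^{-X_i}$ and $\widetilde W_1:=\sum_ie^{-X_i}(X_i)_+$. Throughout the paper we assume
\begin{gather}
\E W_1=1,\qquad \E\sum_ie^{-X_i}X_i=0,\qquad \sigma^2:=\E\sum_ie^{-X_i}X_i^2<\infty,\label{bdry}\\
\E W_1(\log_+W_1)^2+\E\widetilde W_1\log_+\widetilde W_1<\infty,\label{AC}\\
1<\E N<\infty,\qquad\text{no set $a+d\mathbb Z$ contains all the $X_i$ almost surely.}\label{nl}
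\end{gather}
The derivative martingale $Z_n:=\sum_{|u|=n}S(u)e^{-S(u)}$ converges a.s.\ to some $Z\ge0$, and $\P\{Z=0\}$ equals the extinction probability $q$ \cite{A}. Given \eqref{bdry}, condition \eqref{AC} is necessary for a nontrivial limit \cite{Chen}. Buraczewski, Iksanov and Mallein \cite[Theorem 2.1 and Lemma 6.1]{BIM} proved that
\begin{equation}\label{BIM}
\E Z\one_{\{Z\le x\}}\sim\log x\quad(x\to\infty),\qquad Z=\sum_{|u|=k}e^{-S(u)}Z(u)\quad\text{a.s.},
\end{equation}
where $Z(u)$ is the copy of $Z$ built on the subtree of $u$. Under stronger assumptions they refined the first relation and deduced that $Z_n$ has $1$-stable fluctuations of order $n^{-1/2}$, as Maillard and Pain \cite{MP} had shown for branching Brownian motion.

These fluctuations are caused by rare individuals that come close to the front at a late time and found large families. We determine the trace that such individuals leave in the genealogy.

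The Gibbs measure at inverse temperature $\beta$ gives to an individual $u$ of generation $n$ a mass proportional to $e^{-\beta S(u)}$. Let $u_1,u_2,\ldots$ be independent samples from it. We denote by $\P_n$ the joint law of the BRW and the samples, conditioned on generation $n$ being nonempty. For $\beta\ge1$ the overlap $Q_n:=|u_1\wedge u_2|/n$ concentrates on $\{0,1\}$, which is known as one-step replica symmetry breaking \cite{DS,CR,Mal18,Pain}. Derrida and Mottishaw \cite{DM} predicted that the remaining mass is of order $n^{-1/2}$ and has an explicit universal density.

\section{Main results}

\subsection{The overlap of two individuals}\label{res1}

Put $\rho(t):=t_+e^{-t^2/2}$ and $R(s):=\int e^{-st}\rho(t)\dd t$. We consider two regimes.

\smallskip\noindent
{\sc Frozen regime} (F): $\beta>1$ is fixed, $\mu:=1/\beta$, and
\begin{equation}\label{rF}
r_n(k):=\frac1{\sqrt{2\pi\sigma^2}}\Big(\frac{n}{k(n-k)}\Big)^{3/2}.
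\end{equation}
{\sc Critical regime} (C): $\beta=1+\gamma/(\sigma\sqrt n)$ with $\gamma\ge0$ fixed, $\mu:=1$, and
\[
r_n(k):=\frac1{\sqrt{2\pi\sigma^2}}\,\frac{n^{1/2}}{k^{3/2}(n-k)^{1/2}}\,\frac{R(\gamma\sqrt{1-k/n})}{R(\gamma)}.
\]

\begin{theorem}\label{T1}
In both regimes,
\[
\P_n\{|u_1\wedge u_2|=k\}\sim\mu\,r_n(k)\qquad\text{as }\min(k,n-k)\to\infty .
\]
\end{theorem}

\begin{remark}
1) In regime (F), summation over $k$ gives the exact rate of convergence to one-step replica symmetry breaking:
\[
\E_n\,Q_n(1-Q_n)\sim\beta^{-1}\big(\pi/(2\sigma^2n)\big)^{1/2}.
\]

\noindent 2) The case $\gamma=0$ is the critical temperature. Since $R(s)\sim s^{-2}$ as $s\to\infty$, the formula in regime (C) interpolates between the powers $(n-k)^{-1/2}$ and $(n-k)^{-3/2}$.

\noindent 3) Binary branching Brownian motion, observed at integer times and normalized as in \eqref{bdry}, satisfies all our assumptions.
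\end{remark}

\subsection{The genealogy of a sample}\label{res2}

Fix $p\ge2$. Let $\Pi_k$ be the partition of $\{1,\ldots,p\}$ in which $i$ and $j$ share a block when $|u_i\wedge u_j|\ge k$. Define $\omega_1,\omega_2,\ldots$ by $\sum_i\omega_is^i=1-(1-s)^\mu$. The Poisson--Dirichlet law with parameters $(\mu,0)$ gives to a partition $\pi$ with $d$ blocks the mass
\[
\mathrm{PD}_\mu(\pi)=\frac{(d-1)!}{\mu\,(p-1)!}\prod_{B\in\pi}|B|!\,\omega_{|B|}.
\]
The Bolthausen--Sznitman coalescent \cite{BS} jumps from $\pi$ to $\pi'$ at rate
\[
\mathrm{BS}(\pi,\pi')=\frac{(\ell-2)!\,(d-\ell)!}{(d-1)!}
\]
if $\pi'$ is obtained by merging $\ell\ge2$ blocks of $\pi$ into one. All its other rates are zero.

\begin{theorem}\label{T2}
In either regime, let $k_1$, $k_2-k_1$ and $n-k_2$ tend to infinity, and put $t_n:=\sum_{k_1\le k<k_2}r_n(k)$. Then, for all partitions $\pi\neq\pi'$,
\[
t_n^{-1}\,\P_n\{\Pi_{k_2}=\pi,\ \Pi_{k_1}=\pi'\}\to\mathrm{PD}_\mu(\pi)\,\mathrm{BS}(\pi,\pi').
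\]
\end{theorem}

Thus, to first order, the ancestral lines follow a Bolthausen--Sznitman coalescent whose clock advances by $r_n(k)$ in generation $k$.

\subsection{The leftmost individuals}\label{res3}

By \cite{A,Mad17}, the minimum of generation $n$ is $\frac32\log n+O(1)$ in probability on survival, and
\begin{equation}\label{extr}
\sum_{|u|=n}\delta_{S(u)-\frac32\log n}\ \overset{\rm d}{\to}\ \sum_i\sum_{z\in\mathcal D_i}\delta_{\zeta_i+z}.
\end{equation}
Here, given $Z$, the $\zeta_i$ form a Poisson process of intensity $c_*Ze^z\dd z$, where $c_*>0$ is a constant. The decorations $\mathcal D_i$ are independent copies of a point process with smallest point $0$. Let $\Delta\in[0,\infty]$ be its second point. Then $\omega_*:=\E(1-e^{-\Delta})$ is the probability, on survival, that the two lowest points in \eqref{extr} lie in different clusters.

\begin{theorem}\label{T3}
Let $r_n(k)$ be given by \eqref{rF} and let $\min(k,n-k)\to\infty$.

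\noindent(a) The $\P_n$-probability that the two leftmost individuals of generation $n$ have their MRCA in generation $k$ equals $(\omega_*+o(1))r_n(k)$. Ties are broken at random.

\noindent(b) For $x\in\R$, the $\P$-probability that the set $\{u:|u|=n,\ S(u)\le\frac32\log n+x\}$ is nonempty and has its MRCA in generation $k$ is asymptotic to $r_n(k)\,\E[c_*e^xZ\exp(-c_*e^xZ)]$.
\end{theorem}

The results above concern rare events. The last one finds the height at which intermediate overlaps appear in a typical tree. For $0<t_1<t_2<1$ put
\[
\mathsf M_n:=\min\big\{S(u)\vee S(v):\ |u|=|v|=n,\ \lfloor t_1n\rfloor\le|u\wedge v|<\lfloor t_2n\rfloor\big\},\qquad\min\emptyset:=\infty .
\]

\begin{theorem}\label{T4}
For every $x\in\R$,
\[
\lim_{n\to\infty}\P\{\mathsf M_n>2\log n+x\}=\E\exp(-c_*\vartheta e^xZ),\qquad
\vartheta:=\frac1{\sqrt{2\pi\sigma^2}}\int_{t_1}^{t_2}\frac{\dd t}{(t(1-t))^{3/2}}.
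\]
\end{theorem}

Section \ref{disc} describes the method and reviews earlier work. Section \ref{rw} introduces the random walk along a line of descent. The local limit theorem on which everything rests is proved in Section \ref{core}. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{pf1}, and Theorems \ref{T3} and \ref{T4} in Section \ref{pf2}. Facts on walks killed at a hard wall are gathered in the appendix.

\section{Discussion}\label{disc}

\subsection{Our approach}

We replace sampling by Poisson marking of generation $n$. The marks have their MRCA at $u$ when two children of $u$ have marked descendants and no subtree branching off the ancestral line of $u$ contains a mark. Along that line we therefore see a random walk which is killed softly, by its siblings, near a slowly moving boundary. We show that it returns to the boundary at time $k$ with probability asymptotic to a constant times $k^{-3/2}$.

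The constant involves a harmonic function of the time-reversed walk, which is not explicit. However, only its integral against a source term $G$ is needed. This integral equals the mean value at infinity of the potential of $G$, and for our sources the potential is an explicit functional of $Z$. By \eqref{BIM}, the mean value that corresponds to a merger of $\ell$ lines is proportional to
\[
\int_0^\infty \frac{t^\ell e^{-t}}{\ell!}\,\frac{\dd t}{t^2}=\frac1{\ell(\ell-1)}.
\]
This explains both the universality of $r_n(k)$ and the Bolthausen--Sznitman rates.

The idea of treating such functionals of $Z$ as solutions to a Poisson equation comes from \cite{BIM}, which builds on \cite{DL}. The source term in \cite{BIM} needs more than \eqref{AC} to have a finite first moment. Our sources are probabilities multiplied by $e^y$, and for them \eqref{AC} suffices (Lemma \ref{gbar}).

\subsection{Comparison to earlier literature}

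\noindent{\sc Comments on Section \ref{res1}.} For $\beta>1$ and for $\beta=1$, the formulae of Theorem \ref{T1} are those predicted in \cite{DM} from travelling wave equations. They were also discussed through Liouville field theory in \cite{CRSL}. We know of no earlier proof, even for branching Brownian motion. That intermediate overlaps are unlikely is shown in \cite{CR,ABK,Mal18,Pain}. Chataignier and Pain \cite{CP} found sharp asymptotics of the overlap of branching Brownian motion at high temperature, where the decay is exponential. Baverez and Wong \cite{BW} obtained the power $3/2$ in the related fusion problem for Liouville correlation functions.

\smallskip\noindent{\sc Comments on Sections \ref{res2} and \ref{res3}.} The Poisson--Dirichlet limit of the Gibbs weights is known \cite{BRV,Mal18}, and Theorem \ref{T2} describes the next order. Multiple mergers of this type were anticipated in \cite{DM,LMM}, and the law in Theorem \ref{T3}(b) in \cite{MM}. We have not seen Theorem \ref{T4} stated before.

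We do not treat lattice displacements, the case $\E N=\infty$, or the part $\gamma<0$ of the critical window. The law of the overlap distribution given the tree is not determined here either.

\section{A random walk with siblings associated with BRW}\label{rw}

Define a random variable $\xi$ and a finite point process $\Omega$ by
\[
\E F(\xi,\Omega)=\E\sum_ie^{-X_i}F\Big(X_i,\sum_{l\ne i}\delta_{X_l}\Big).
\]
Let $(\xi_j,\Omega_j)_{j\ge1}$ be independent copies of this pair, and put $S_0:=0$, $S_j:=\xi_1+\dots+\xi_j$. The walk $S$ is centered and nonlattice, with variance $\sigma^2$. We use the many-to-one formula (see \cite{Shi}) in the following form. If a nonnegative function $F$ of the displacements of the ancestors of $u$ and of their siblings is summed over $|u|=k$, then the mean of the sum is
\begin{equation}\label{m21}
\E\big[e^{S_k}F\big((\xi_j,\Omega_j)_{j\le k}\big)\big].
\end{equation}
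Put $\Sigma:=\sum_{z\in\Omega}(1+z_+)e^{-z}$. Distinguishing whether or not $\widetilde W_1\le W_1^2$, we get from \eqref{AC} that
\begin{equation}\label{Sig}
\E(\log_+\Sigma)^2\le\E W_1\big(\log_+(W_1+\widetilde W_1)\big)^2<\infty .
\end{equation}

For $c>0$ define
\[
w_c(y):=\E \exp(-ce^{-y}Z),\qquad h_c(y):=\E Z\exp(-ce^{-y}Z),\qquad
\cL_cg(y):=\E\,g(y+\xi)\prod_{z\in\Omega}w_c(y+z).
\]
Then $w_c(-\infty)=q$ and $w_c'(y)=ce^{-y}h_c(y)$. By \eqref{BIM} and Karamata's Abelian theorem,
\begin{equation}\label{hc}
\cL_ch_c=h_c,\qquad\int e^{-y}h_c(y)\dd y=\frac{1-q}c,\qquad h_c(y)\sim y,\quad1-w_c(y)\sim cye^{-y}\quad(y\to\infty).
\end{equation}

We write $\theta:=(2/(\pi\sigma^2))^{1/2}$ and $\|g\|:=\sum_{l\in\mathbb Z}(1+l_+)\sup_{[l,l+1]}|g|$. The value of the constant $C$ may change from line to line.

\begin{lemma}\label{gbar}
Let $C_0>0$ and $y\in\R$. Given the first generation, let the children succeed independently, the $i$th one with probability at most $C_0(1+(y+X_i)_+)e^{-y-X_i}$. Then the probability of at least two successes is at most $e^{-y}\bar g(y)$, where $\bar g$ depends only on $C_0$ and on the law of the BRW, and $\|\bar g\|<\infty$.
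\end{lemma}
\begin{proof}
We may take $\bar g(y)=e^y\E\min\{1,C_0^2e^{-2y}((1+y_+)W_1+\widetilde W_1)^2\}$. Then
\[
\|\bar g\|\le C+C\,\E\sum_{l\ge0}(1+l)e^l\Big(\min\{1,(1+l)^2e^{-2l}W_1^2\}+\min\{1,e^{-2l}\widetilde W_1^2\}\Big).
\]
Split the first sum at $e^l=(3+W_1)\log(3+W_1)$ and the second at $e^l=2+\widetilde W_1$. They are at most $C(3+W_1)\log^2(3+W_1)$ and $C(2+\widetilde W_1)\log(2+\widetilde W_1)$, respectively. Both bounds are integrable by \eqref{AC}.
\end{proof}

\section{A local limit theorem for the softly killed random walk}\label{core}

\subsection{Auxiliary results}

Let $(\xi_j,\eta_j,\Lambda_j)_{j\ge1}$ be independent copies of a triple $(\xi,\eta,\Lambda)$ with $\eta\in\{0,1\}$, $\P\{\eta=1\}>0$, $\Lambda\ge1+|\xi|$ and $\E\Lambda^2<\infty$. Call step $j$ \emph{good} if $\eta_j=1$. Fix $B\ge2$ and put $\lambda_j:=B\log(j+2)$, so that $\lambda_{i+j}\le\lambda_i+\lambda_j$. Define
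\[
\cE_k(x):=\{x+S_j>-\lambda_j\text{ for all good }j\le k\},\qquad\cB_j:=\{S_{j-1}\le\Lambda_j+\lambda_j\}.
\]
When a horizon $k$ is given, a hat denotes the same object built from the reversed triples $(-\xi_{k+1-i},\eta_{k+1-i},\Lambda_{k+1-i})$. In particular, $\hat S_i=S_{k-i}-S_k$.

The next lemma also holds with $-\xi$ in place of $\xi$. When all steps are good, bounds of this kind are classical; see \cite{PP,Mal16}.

\begin{lemma}\label{ballot}
Uniformly in $x,y,z\in\R$, $t\ge0$, $k\ge0$ and $D\ge1$, the following hold.

\noindent(a) $\P\,\cE_k(x)\le C(1+x_+)(k+1)^{-1/2}$.

\noindent(b) $\sum_{D\le j<2D}\P\{\cE_j(x),\,x+S_j\le t\}\le C(1+x_+)\min\{D^{1/2},(t+\lambda_D)^2D^{-1/2}\}$. The sum over all $j\ge0$ is at most $C(1+x_+)(1+t)$.

\noindent(c) $\P\{\cE_{\lfloor k/3\rfloor}(x),\,\hat\cE_{\lfloor k/3\rfloor}(y),\,S_k\in[z,z+1]\}\le C(1+x_+)(1+y_+)(k+1)^{-3/2}$.

\noindent(d) $\eps_I:=\sum_{j>I}\E[\Lambda_j+\lambda_j;\,\cE_{j-1}(0)\cap\cB_j]\to0$ as $I\to\infty$.
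\end{lemma}

\begin{proof}
Let $\cE^0_k(x)$ be defined like $\cE_k(x)$, with $0$ in place of $-\lambda_j$. By Wald's identities, the values of $S$ at good times form a centered random walk with finite positive variance. Outside an event of exponentially small probability, a fixed positive fraction of the first $k$ steps is good. Hence, by \eqref{A1},
\begin{equation}\label{crude}
\P\,\cE_k^0(x)\le C(1+x_+)k^{-1/2},\qquad\P\,\cE_k(x)\le C(x_++\lambda_k)k^{-1/2}.
\end{equation}
By the first bound, a walk started below $t$ makes a good step ending below $-\lambda_{2D}$ within $C(t+\lambda_D)^2$ steps, with probability at least $1/2$. Restarting at successive visits to $(-\infty,t]$, we obtain
\begin{equation}\label{occ}
\sum_{D\le j<2D}\P\{\cE_j(x),\,x+S_j\le t\}\le C\,\P\,\cE_D(x)\,\min\{D,(t+\lambda_D)^2\}.
\end{equation}
Take $t=0$, use \eqref{crude} and sum over dyadic $D$. This gives $\sum_j\P\{\cE_j(x),x+S_j\le0\}\le C(1+x_+)$.

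(a) Call a good $j$ with $x+S_j\le0$ a violation. On $\cE_{3k}(x)$ there are three cases: there is no violation up to time $2k$; the last violation up to time $2k$ occurs at some $j\le k$; or there is a violation in $(k,2k]$. In the third case we restart at the first such violation. By the Markov property and \eqref{crude}, $\P\,\cE_{3k}(x)$ is at most
\[
\frac{C(1+x_+)}{\sqrt k}+\frac C{\sqrt k}\sum_{j\le k}\P\{\cE_j(x),x+S_j\le0\}+\frac{C(x_++\lambda_k)}{\sqrt k}\cdot\frac{\lambda_{3k}}{\sqrt k}\le\frac{C(1+x_+)}{\sqrt k}.
\]

(b) Insert (a) into \eqref{occ}, and then sum over dyadic $D$.

(c) Apply (a) to the first and last thirds of the steps, and \eqref{A2} to the middle third.

(d) Put $\chi_D(t):=t\min\{D^{1/2},t^2D^{-1/2}\}$. The variable $\Lambda_j$ is independent of the earlier steps. So by (b), the terms with $D\le j-1<2D$ add up to at most
\[
C\,\E\chi_D(\Lambda+\lambda_D)\le C\big(\E\chi_D(\Lambda)+\chi_D(\lambda_D)\big).
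\]
Over dyadic $D$ we have $\sum_D\chi_D(\Lambda)\le C\Lambda^2$ and $\sum_D\chi_D(\lambda_D)<\infty$.
\end{proof}

\subsection{New results}

Fix $q_1\in(q,1)$ such that $\E Nq_1^{N-1}<1$. A measurable function $\psi:\R\to[0,1]$ is called \emph{$A$-admissible} if
\[
1-\psi(y)\le A(1+y_+)e^{-y}\ \text{ for all }y,\qquad\psi(y)\le q_1\ \text{ for }y\le-A .
\]
Each $w_c$ is $A$-admissible for some $A$. An \emph{$A$-scheme} of length $k$ consists of $A$-admissible functions $\psi_1,\ldots,\psi_k$ and numbers $0=b_0\le\dots\le b_k$ such that $b_j-b_i\le2\log(1+j-i)$ for $i\le j$. Given a scheme, put
\[
\kappa_j:=\prod_{z\in\Omega_j}\psi_j(x+S_{j-1}+z-b_j),\qquad\cJ(x,g):=\E\Big[g(x+S_k-b_k)\prod_{j=1}^k\kappa_j\Big].
\]

\begin{theorem}\label{LLT}
(i) For every $A$-scheme and every $g\ge0$, with $C$ depending on $A$ but not on the scheme,
\[
k^{3/2}\cJ(x,g)\le C(1+x_+)\|g\|,\qquad k^{3/2}\int e^{-x}\cJ(x,g)\dd x\le C\|g\|+C\int e^{-y}g(y)\dd y .
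\]
(ii) For each $c>0$ there is a function $\varphi_c$ with $0\le\varphi_c(y)\le C(1+y_+)$ such that, whenever $g\ge0$ and $\|g\|<\infty$,
\[
\Phi_c(g):=\lim_{L\to\infty}\frac1L\int_0^L\sum_{j\ge0}\cL_c^jg(x)\dd x=\int g(y)\varphi_c(y)\dd y .
\]
(iii) Consider $A$-schemes indexed by $n$, with $k\to\infty$. Assume that, for each fixed $j$,
\[
b_j\to0,\qquad b_k-b_{k-j}\to0,\qquad\psi_j\to w_c,\qquad\psi_{k-j}\to w_{c'},
\]
the last two locally uniformly. Let $0\le g_n\le\bar g$ with $\|\bar g\|<\infty$, and let $g_n$ converge locally uniformly to a continuous function $g$. Then, locally uniformly in $x$,
\[
k^{3/2}\cJ(x,g_n)\to\frac{h_c(x)\,\Phi_{c'}(g)}{\sqrt{2\pi\sigma^2}}.
\]
If in addition $\sup_n\int e^{-y}g_n(y)\dd y<\infty$, then
\[
k^{3/2}\int e^{-x}\cJ(x,g_n)\dd x\to\frac{1-q}c\cdot\frac{\Phi_{c'}(g)}{\sqrt{2\pi\sigma^2}}.
\]
\end{theorem}

\begin{proof}
{\sc Construction of the killing.} For $a>0$ put $\bar\kappa_j:=q_1^{\Omega_j((-\infty,a])}$. Since $\E N<\infty$,
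\[
\varrho:=\E e^{\xi_1}\bar\kappa_1\to\E Nq_1^{N-1}\qquad\text{as }a\to\infty.
\]
Fix $a$ so large that $\varrho<1$ and $\P\{|\xi_1|\le a,\ \bar\kappa_1<1\}>0$. Take independent uniform variables $\upsilon_j$ on $(0,1)$. Declare step $j$ good if $|\xi_j|\le a$, $\bar\kappa_j<1$ and $\upsilon_j>q_1$. With $\Sigma_j$ built from $\Omega_j$, put
\[
\Lambda_j:=1+|\xi_j|+2\log_+\big(2A\Sigma_j/(1-\upsilon_j)\big).
\]
This variable is square integrable by \eqref{Sig}.

Let $\psi$ be $A$-admissible and $\kappa=\prod_{z\in\Omega_j}\psi(y+z)$. For $y\ge0$ we have $1-\kappa\le2Ae^{-y/2}\Sigma_j$. Therefore
\begin{equation}\label{kill}
j\text{ good and }\upsilon_j\le\kappa\ \Rightarrow\ y>-A-a;\qquad\quad\upsilon_j>\kappa\ \Rightarrow\ y\le\Lambda_j-|\xi_j| .
\end{equation}
Say that the walk is killed at step $j$ if $\upsilon_j>\kappa_j$. Let $\cA$ be the event that it survives $k$ steps, and put $Y:=x+S_k-b_k$. Then $\cJ(x,g)=\E[g(Y);\cA]$. At step $j=k+1-i$ we use \eqref{kill} with
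\begin{equation}\label{two}
y=x+S_{j-1}-b_j=Y+\hat S_i+(b_k-b_j),\qquad0\le b_k-b_j\le2\log i .
\end{equation}

{\sc Proof of (i).} If $B$ is large in terms of $A$ and $a$, then \eqref{kill} and \eqref{two} give
\[
\cA\cap\{Y\in[l,l+1]\}\subset\cE_k(x)\cap\hat\cE_k(l+1).
\]
The first bound now follows from Lemma \ref{ballot}(c).

For the second, let $T$ be the first $j\in\{0,\ldots,k-1\}$ with $x+S_j>-A-a$, and $T:=k$ if there is none. For $i\le T$ we have $\kappa_i\le\bar\kappa_i$. On $\{T=j<k\}$, apply the first bound to the remaining steps, which again form an $A$-scheme. Since $k/(k-j)\le j+1$, we get
\begin{equation}\label{dom}
k^{3/2}e^{-x}\cJ(x,g)\le C\|g\|F(x)+k^{3/2}e^{-x}\E\Big[g(Y)\prod_{i\le k}\bar\kappa_i\Big],
\end{equation}
where
\[
F(x):=\sum_{j\ge0}(j+1)^{3/2}e^{-x}\E\Big[(1+(x+S_j)_+)\prod_{i\le j}\bar\kappa_i;\ x+S_j>-A-a\Big].
\]
Substituting $y=x+S_j$ shows that $\int F\le C\sum_j(j+1)^{3/2}\varrho^j<\infty$. In the same way, the integral of the last term in \eqref{dom} is at most $k^{3/2}\varrho^k\int e^{-y}g(y)\dd y$. This proves (i).

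We record a consequence of the construction. By Lemma \ref{ballot}(a), $\cL_c^I1(x)\le\P\,\cE_I(x)\to0$ as $I\to\infty$. Since $\cL_ch_c=h_c$ and $h_c(y)\sim y$, it follows that
\begin{equation}\label{sub}
\cL_c^If\to0\ \text{ pointwise, if $f$ is bounded on left half-lines and $f(y)=o(y)$ as $y\to\infty$.}
\end{equation}
Indeed, $|f|\le\eps h_c+C_\eps$ for each $\eps>0$.

{\sc Proof of (ii).} Start the walk $-S$ at $y$, and kill it at step $i$ if $\upsilon_i>\prod_{z\in\Omega_i}w_c(y-S_i+z)$. In this part of the proof the events $\cE_j$ and $\cB_j$ refer to $-S$. Let $O_L(y)$ be the mean time that this walk spends alive in $[0,L]$. Reversing the order of the steps gives
\[
\int_0^L\sum_j\cL_c^jg(x)\dd x=\int g(y)O_L(y)\dd y .
\]
By \eqref{kill} and Lemma \ref{ballot}(b), $O_L(y)\le C(1+y_+)L$ for $L\ge1$.

Let $O^I_L(y)$ be the same mean time under a modified rule: keep the soft killing during the first $I$ steps, and afterwards kill at the first $i\ge I$ with $y-S_i\le0$. With $\hat H$ as in the appendix, \eqref{A4} yields
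\[
L^{-1}O_L^I(y)\to2\sigma^{-2}\hat h_I(y),\qquad\hat h_I(y):=\E[\hat H(y-S_I);\text{ alive after $I$ steps}].
\]

Let $|y|\le M$, and take $B$ large in terms of $M$. Under either rule, being alive at time $i$ implies $\cE_i(0)$. By \eqref{kill}, the two rules can disagree at time $i$ only if $\cB_j$ occurs for some $j\in(I,i+1]$. By Lemma \ref{ballot}(b), times beyond $L^3$ contribute $O(L^{1/2})$ under either rule. For $j\le L^3+1$, the same lemma shows that on $\cB_j$ the conditional mean time spent alive in $[0,L]$ from time $j-1$ on is at most $C(\Lambda_j+\lambda_j)L$. Thus
\[
\limsup_{L\to\infty}L^{-1}|O_L(y)-O_L^I(y)|\le C\eps_I\qquad\text{for }|y|\le M.
\]
By Lemma \ref{ballot}(d), the limit $\varphi_c(y):=\lim_LO_L(y)/L$ exists, and
\begin{equation}\label{hI}
\hat h_I\to\tfrac12\sigma^2\varphi_c\quad\text{locally uniformly as }I\to\infty .
\end{equation}
Dominated convergence completes the proof of (ii).

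{\sc Proof of (iii).} It is enough to treat a fixed $x$, because a shift of $x$ by $o(1)$ can be absorbed into the $\psi_j$ and $g_n$. By (i) and (ii), we may assume that $g_n=g$ is continuous and supported in $[-M,M]$.

Let $k':=\lfloor k/2\rfloor$. Let $\cA^I$ be the event that the walk is not killed in its first $I$ steps or its last $I$ steps, and that
\[
x+S_j>0\quad(I\le j\le k'),\qquad x+S_j>b_k\quad(k'\le j\le k-I).
\]
Take $B$ large in terms of $A$, $a$, $x$ and $M$, and work on $\{|Y|\le M\}$. By \eqref{kill}, \eqref{two} and $b_k\le2\log(1+k)$, each of $\cA$ and $\cA^I$ implies $\cE_k(0)\cap\hat\cE_k(0)$.

If exactly one of these two events occurs, then either the walk is killed at a step in $(I,k-I]$, or one of the displayed constraints fails. By \eqref{kill} and \eqref{two} again, $\cB_j$ or $\hat\cB_j$ then occurs for some $j\in(I,k/2+2]$.

On $\cB_j\cap\cE_k(0)$, the walk made of the last $k-j$ steps satisfies $\cE_{k-j}(S_j+\lambda_j)$, and $S_j+\lambda_j\le2(\Lambda_j+\lambda_j)$. Apply Lemma \ref{ballot}(c) to these steps, and argue symmetrically for $\hat\cB_j$. We obtain
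\begin{equation}\label{sym}
\lim_{I\to\infty}\limsup_{n\to\infty}k^{3/2}\,\P\{\cA\triangle\cA^I,\ |Y|\le M\}=0 .
\end{equation}

Now fix $I$. Integrating out the last $I$ steps produces a function of $y=x+S_{k-I}-b_k$. It converges locally uniformly to the continuous function $\cL_{c'}^Ig$, because the $\Omega_j$ are finite. It is dominated by $C\,\P\{|y+S_I|\le M\}$, which has finite norm $\|\cdot\|$. Condition on the first $I$ steps and apply Lemma \ref{hard} to the middle ones. By dominated convergence,
\[
k^{3/2}\E[g(Y);\cA^I]\to\frac\theta{\sigma^2}\,\cL_c^IH(x)\int\cL_{c'}^Ig(y)\,\hat H(y)\dd y=\frac\theta{\sigma^2}\,\cL_c^IH(x)\int g(y)\hat h_I(y)\dd y ,
\]
where $\hat h_I$ is built from $w_{c'}$.

Let $I\to\infty$. By \eqref{sub} with $f=H-h_c$, we have $\cL_c^IH(x)\to h_c(x)$. By \eqref{hI}, the integral tends to $\frac12\sigma^2\Phi_{c'}(g)$. Since $\theta/2=(2\pi\sigma^2)^{-1/2}$, the first assertion follows from \eqref{sym}. The second follows from the first, \eqref{dom} and \eqref{hc}.
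\end{proof}

We now compute $\Phi_c$ for the sources that we shall need. Let $\nu_y$ be a Poisson variable with random mean $ce^{-y}Z$. By \eqref{BIM}, it is the sum of contributions of the children, which given $\cF_1$ are independent and distributed as $\nu_{y+X_i}$. For $\ell\ge2$, put
\[
G_{\ell,c}(y):=e^y\,\P\{\nu_y=\ell,\text{ and at least two children contribute}\},\qquad G_c:=\sum_{\ell\ge2}G_{\ell,c}.
\]
These functions are continuous, and they have finite norm by Lemma \ref{gbar}.

\begin{corollary}\label{flux}
We have $\Phi_c(G_{\ell,c})=c/(\ell(\ell-1))$ and $\Phi_c(G_c)=c$.
\end{corollary}
\begin{proof}
The function $U(y):=e^y\P\{\nu_y=\ell\}$ solves the Poisson equation $U=\cL_cU+G_{\ell,c}$. By \eqref{hc},
\begin{equation}\label{nu2}
U(y)\le e^y\P\{\nu_y\ge2\}=e^y(1-w_c(y))-ch_c(y)=o(y).
\end{equation}
Hence \eqref{sub} gives $U=\sum_j\cL_c^jG_{\ell,c}$. Substitute $t=ce^{-y}Z$, and use \eqref{BIM} and dominated convergence:
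\[
\frac1L\int_0^LU(y)\dd y=\frac c{\ell!}\int_0^\infty t^{\ell-2}e^{-t}\,\frac{\E[Z;\,t<cZ\le te^L]}L\dd t\to\frac c{\ell(\ell-1)}.
\]
Summation over $\ell$, justified by Theorem \ref{LLT}(ii), gives the second formula.
\end{proof}

\section{Proofs related to the Gibbs measures}\label{pf1}

\subsection{Marking the last generation}

Besides (F) and (C) we use a ground state regime (G). Put $\alpha:=1/2$ in regime (C), $\alpha:=3/2$ in the other two, and $a_m:=\alpha\log_+m$.

For $0\le m\le n$ and $y\in\R$, define the law $\P_{m,y}$ as follows. In regimes (F) and (C), given the BRW, each individual $u$ of generation $m$ independently receives a Poisson number of marks with mean $e^{-\beta(y+S(u)-a_m)}$. In regime (G), it receives one mark if $y+S(u)-a_m\le0$ and none otherwise. Let $K$ be the total number of marks, and put $\phi_m(y):=\P_{m,y}\{K=0\}$. This function is nondecreasing. In regime (C) it also depends on $n$, through $\beta$.

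Under $\P_{m,x}$, given $\cF_j$, the marked subtrees of the individuals $v$ of generation $j$ are independent, with laws $\P_{m-j,\,x+S(v)-b_j}$, where $b_j:=a_m-a_{m-j}$. Note that $b_j-b_i\le\alpha\log(1+j-i)$ for $i\le j$.

\begin{lemma}\label{inputs}
(a) If $m\le n$, $m\to\infty$ and $m/n\to t$, then $\phi_m\to w_{c(t)}$ locally uniformly. Here $c(t)$ is a positive constant in regime (F), $c(t)=c_*$ in regime (G), and $c(t)=\theta R(\gamma\sqrt t)$ in regime (C).

\noindent(b) There is $A$ such that all the $\phi_m$, $0\le m\le n$, are $A$-admissible and satisfy $\phi_m(-A)\le(q+q_1)/2$.
\end{lemma}
\begin{proof}
(a) By monotonicity, pointwise convergence suffices. In regime (G) it follows from \eqref{extr}. In regime (F) it is the result of Madaule \cite{Mad17} (see also \cite{BRV}) that, for some $c>0$ and all $s>0$,
\[
\E\exp\Big(-sm^{3\beta/2}\sum_{|u|=m}e^{-\beta S(u)}\Big)\to\E\exp(-cs^{1/\beta}Z).
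\]
In regime (C), we use that for bounded continuous $F$,
\begin{equation}\label{SH}
\sqrt m\sum_{|u|=m}e^{-S(u)}F\big(S(u)/(\sigma\sqrt m)\big)\to\theta Z\int F(s)\rho(s)\dd s\quad\text{in probability};
\end{equation}
see \cite{AS}, \cite[Theorem 1.2]{Mad16} and \cite{Pain}. Recall also that $\min_{|u|=m}S(u)\to\infty$ a.s.\ \cite[Lemma 3.1]{Shi}, and note that $m^{\beta-1}\to1$. So the total intensity of the marks tends in probability to $e^{-y}\theta ZR(\gamma\sqrt t)$.

(b) The bound on $\phi_m(-A)$ follows from (a) for large $m$. For each of the remaining $m$, it follows from $\phi_m(-\infty)\le q$.

For the tail bound we may assume $y\ge1$ and $m\ge1$. We use the curved barrier of \cite{Mal16}. Put $Y_j:=y+S_j-b_j$ and $V_j:=\{Y_i>0\text{ for all }i<j\}$. Count first the individuals that cross the barrier, and then the marks on individuals that never do. By \eqref{m21},
\[
e^y(1-\phi_m(y))\le\sum_{j=1}^me^{b_j}\E[e^{Y_j};V_j,Y_j\le0]+m^\alpha\E[e^{(1-\beta)Y_m};V_{m+1}],
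\]
where the last term is absent in regime (G). Lemma \ref{ballot}(c), with all steps good, gives
\[
\P\{V_j,\ Y_j\in[l,l+1]\}\le C(1+y)(1+l_+)j^{-3/2}.
\]
Since $\sum_{j\le m}e^{b_j}j^{-3/2}\le C$, the sum is at most $C(1+y)$. The same bound holds for the last term, by the preceding display in regime (F) and by Lemma \ref{ballot}(a) in regime (C).
\end{proof}

Fix an event concerning the marked subtree of an individual $u$ of generation $k<m$. Suppose that it implies that at least two children of $u$ have marked descendants, and denote by $e^{-y}g(y)$ its probability under $\P_{m-k,y}$. By Lemmas \ref{gbar} and \ref{inputs}(b), we have $g\le\bar g$ for a fixed $\bar g$ of finite norm. By \eqref{m21},
\begin{equation}\label{key}
\P_{m,x}\{\text{the marks have their MRCA $u$ in generation $k$, and the event occurs}\}=e^{b_k-x}\cJ(x,g),
\end{equation}
for the scheme with $\psi_j=\phi_{m-j}$. In particular, Theorem \ref{LLT}(i) gives, for $1\le k<m$,
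\begin{equation}\label{ub}
\P_{m,x}\{\text{the marks have their MRCA in generation }k\}\le C(1+x_+)e^{-x}\Big(\frac m{m-k}\Big)^\alpha k^{-3/2}.
\end{equation}
The sum of the right-hand side over $I\le k<m$ is at most $C(1+x_+)e^{-x}I^{-1/2}$ if $\alpha=1/2$. If $\alpha=3/2$, the same is true of the sum over $I\le k\le m-I$.

For the rest of this section we work in regime (F) or (C). Given the BRW and $K=p$, the marks, labelled at random, are $p$ independent samples from the Gibbs measure. Also, $\int_0^\infty e^{-s}s^{p-1}\dd s/p!=1/p$. Hence, for any event $\mathcal D$ concerning $p$ samples,
\begin{equation}\label{samp}
\P\{\text{generation $n$ is nonempty}\}\,\P_n(\mathcal D)=\beta p\int\P_{n,x}\{K=p,\ \mathcal D\}\dd x .
\end{equation}
The first factor tends to $1-q$.

Let $m\to\infty$ and $m/n\to t$. For $s\in[0,1)$, Lemma \ref{inputs}(a) gives
\[
\E_{m,y}s^K=\phi_m\big(y-\beta^{-1}\log(1-s)\big)\to\E\exp\big(-c(t)e^{-y}Z(1-s)^\mu\big).
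\]
Thus $K$ converges in law, locally uniformly in $y$, to the total size of $\nu_y$ \emph{families}. Here $\nu_y$ is built with $c=c(t)$, and the sizes of the families are independent with law $(\omega_i)$. Note that $\omega_1=\mu$.

\subsection{Proof of Theorem \ref{T1}}

Passing to a subsequence, assume that $(n-k)/n\to t$. Then
\begin{equation}\label{rn}
r_n(k)\sim\frac{e^{b_k}k^{-3/2}}{\sqrt{2\pi\sigma^2}}\cdot\frac{c(t)}{c(1)},\qquad b_j=a_n-a_{n-j}.
\end{equation}
Let $e^{-y}g_n(y)$ be the $\P_{n-k,y}$-probability that $K=2$ and that the two marks descend from different children. Conditioning on the first generation shows that $g_n\to\mu^2G_{2,c(t)}$ locally uniformly. Moreover, $\int e^{-y}g_n(y)\dd y\le1$ by \eqref{samp}.

Since $k\to\infty$ and $n-k\to\infty$, the schemes in \eqref{key} with $m=n$ satisfy the assumptions of Theorem \ref{LLT}(iii), with $c=c(1)$ and $c'=c(t)$. By \eqref{samp}, \eqref{key} and Corollary \ref{flux},
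\[
(1-q)\,\P_n\{|u_1\wedge u_2|=k\}\sim\frac2\mu\cdot\frac{e^{b_k}k^{-3/2}}{\sqrt{2\pi\sigma^2}}\cdot\frac{1-q}{c(1)}\cdot\frac{\mu^2c(t)}2\sim(1-q)\,\mu\,r_n(k).\qquad\qed
\]

\subsection{Proof of Theorem \ref{T2}}

We first identify the families with lines of descent.

\begin{lemma}\label{fam}
Let $m/n\to t$, $y_n\to y$ and $j\le j'$, with $j\to\infty$ and $m-j'\to\infty$. Under $\P_{m,y_n}$, group the marks according to their ancestor in generation $j$. With probability tending to $1$, the ancestors in generation $j'$ give the same groups. The multiset of group sizes converges in law to that of the sizes of $\nu_y$ families.
\end{lemma}
\begin{proof}
Fix $I$. Given $\cF_I$, the numbers of marks below the individuals $v$ of generation $I$ converge to the total sizes of independent collections of $\nu_{y+S(v)}$ families. By \eqref{BIM}, there are $\nu_y$ families altogether. By \eqref{nu2}, the conditional probability that some $v$ gets two families is at most $\sum_{|v|=I}e^{-S(v)}o(S(v))$. This tends to $0$ a.s.\ as $I\to\infty$, since the minimum diverges and $Z_I\to Z$.

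It remains to show that the groups in generations $I$ and $m-I$ agree with high probability. For $p\ge2$ we have $e^{-s}s^p\le C_pe^{-s/2}(s/2)^2$. So the probability that $K=p$ and that two given marks have their MRCA in generation $k$ is at most a constant times the left-hand side of \eqref{ub}, taken at $x=y_n+\beta^{-1}\log2$. The sum over $I\le k\le m-I$ is $O(I^{-1/2})$. As $K$ is tight, the lemma follows.
\end{proof}

If $\pi'$ is not coarser than $\pi$, there is nothing to prove. Otherwise, let $B_0$ be a block of $\pi'$ that consists of $\ell\ge2$ blocks of $\pi$. Let $\pi_0$ be the restriction of $\pi$ to $B_0$, and put $p_0:=|B_0|$.

For $|u|=k_1$, let $\mathcal D(u)$ be the event that there are exactly $p_0$ marks below $u$ and that, when these are labelled at random by $B_0$, their ancestors in generation $k_2$ induce $\pi_0$.

Fix $s_1,\ldots,s_p\in[0,(q_1-q)/2]$. For $|v|=k_1$, let $\chi(v):=1$ if there is no mark below $v$, $\chi(v):=s_i$ if there are $i\in\{1,\ldots,p\}$ marks, and $\chi(v):=0$ otherwise. We shall also use a second version of $\chi$, which is set to $0$ unless all the marks below $v$ have the same ancestor in generation $k_2$. For either version, put
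\[
\Theta_n(s):=\int\E_{n,x}\sum_{|u|=k_1}\one_{\mathcal D(u)}\prod_{|v|=k_1,\,v\ne u}\chi(v)\dd x .
\]

Decompose according to the generation $k\in[k_1,k_2)$ of the MRCA of the marks below $u$. As in \eqref{key}, the $k$th term equals $e^{b_k}\int e^{-x}\cJ(x,g_n)\dd x$, where now
\[
\psi_j(y)=\E_{n-j,y}\prod_{|v|=k_1-j}\chi(v)\quad(j\le k_1),\qquad\psi_j=\phi_{n-j}\quad(j>k_1).
\]
Here $e^{-y}g_n(y)$ is the $\P_{n-k,y}$-probability that $K=p_0$, that the marks induce $\pi_0$ in generation $k_2-k$, and that their MRCA is the root.

We have $\phi_{n-j}\le\psi_j\le\phi_{n-j}+\max_is_i$, so these are $A$-schemes by Lemma \ref{inputs}(b). By Theorem \ref{LLT}(i), every term is $O(r_n(k))$.

Suppose that $k-k_1\to\infty$, $k_2-k\to\infty$ and $(n-k)/n\to t$. For both versions of $\chi$ and each fixed $j$, Lemma \ref{fam} gives
\[
\psi_j\to w_c\quad\text{with}\quad c=c(1)\Big(1-\sum_{i\le p}\omega_is_i\Big).
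\]
Also, $\psi_{k-j}\to w_{c(t)}$. Apply Lemma \ref{fam} to the subtrees of the children of the root. This gives $g_n\to\varpi\,G_{\ell,c(t)}$ locally uniformly, where
\[
\varpi:=\frac{\ell!}{p_0!}\prod_{B\in\pi_0}|B|!\,\omega_{|B|}
\]
is the probability that $\ell$ families have $p_0$ members in total and induce $\pi_0$ under a random labelling.

Theorem \ref{LLT}(iii), Corollary \ref{flux} and \eqref{rn} now give the limit of the $k$th term divided by $r_n(k)$. It does not depend on $t$. Any bounded number of terms at the two ends of $[k_1,k_2)$ contributes $o(t_n)$, because $r_n(k+1)/r_n(k)\to1$ uniformly on this interval. Therefore
\begin{equation}\label{gf}
\frac{\Theta_n(s)}{t_n}\to\frac\varpi{\ell(\ell-1)}\cdot\frac{1-q}{1-\sum_i\omega_is_i}.
\end{equation}
Both sides are power series in $s$ with nonnegative coefficients, and the convergence holds on a cube. Hence the coefficients converge.

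The two versions of $\chi$ have the same limit. So configurations of $p$ marks in which a second line also splits between generations $k_1$ and $k_2$ have weight $o(t_n)$. By \eqref{samp}, this proves the theorem when $\pi'$ involves more than one merger.

Finally, let $B_0$ be the only merged block. Suppose that $\pi'$ has $n_i$ other blocks of size $i$, so that $\sum_in_i=d-\ell$. Use the second version of $\chi$. The coefficient of $\prod_is_i^{n_i}$ in $(1-\sum_i\omega_is_i)^{-1}$ is $(d-\ell)!\prod_i\omega_i^{n_i}/n_i!$. Given a configuration counted by this coefficient, a random labelling of all $p$ marks assigns $B_0$ to $u$ and reproduces the other blocks with probability $p_0!\prod_in_i!\,(i!)^{n_i}/p!$. By \eqref{samp} and \eqref{gf},
\[
\frac{\P_n\{\Pi_{k_2}=\pi,\ \Pi_{k_1}=\pi'\}}{t_n}\to\frac p\mu\cdot\frac{(\ell-2)!\,(d-\ell)!}{p!}\prod_{B\in\pi}|B|!\,\omega_{|B|}=\mathrm{PD}_\mu(\pi)\,\mathrm{BS}(\pi,\pi').\qquad\qed
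\]

\section{Proofs related to the leftmost individuals}\label{pf2}

We now work in regime (G). Denote by $e^{-y}\gamma_m(y)$ the $\P_{m,y}$-probability that at least two children of the root have marked descendants. Then $\gamma_m\le\bar g$, and by Lemma \ref{inputs}(a), $\gamma_m\to G_{c_*}$ locally uniformly.

\subsection{Proof of Theorem \ref{T3}}

(b) By \eqref{key}, the probability equals $e^{b_k+x}\cJ(-x,\gamma_{n-k})$. By Theorem \ref{LLT}(iii) and Corollary \ref{flux}, this is asymptotic to $r_n(k)c_*e^xh_{c_*}(-x)$, as claimed.

(a) Let $m=n-k$. Let $F_m$ be the law of $a_m$ minus the second smallest position in generation $m$, restricted to the event that the two leftmost individuals descend from different children of the root.

Condition on $\cF_1$ and apply \eqref{extr} to each subtree. In the limit, the first point of the $i$th subtree lies at $-y$ with density $w_{c_*}'(y+X_i)$. This subtree has exactly one point below $-y$ with probability $\omega_*w'_{c_*}(y+X_i)$. There are no ties between different subtrees, since first points have continuous laws. Hence $F_m$ converges vaguely to the measure with density
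\[
f(y)=\omega_*\E\sum_{i\ne l}w_{c_*}'(y+X_i)\,w_{c_*}'(y+X_l)\prod_{j\ne i,l}w_{c_*}(y+X_j)=2\omega_*e^{-y}G_{2,c_*}(y).
\]

The two leftmost individuals of generation $n$ have their MRCA at $u$ if and only if two things happen. The two leftmost descendants of $u$ split at $u$, and all individuals outside the subtree of $u$ come after the second of them. Let $\Psi(y):=\E[e^{S_k}\prod_j\kappa_j]$, where the $\kappa_j$ belong to the scheme in \eqref{key} for generation $n$ and are evaluated at $x=y+b_k-S_k$. This function is nondecreasing. By \eqref{m21}, the unconditioned probability $P$ of our event lies between $\int\Psi(y)F_m(\mathrm dy)$ and $\int\Psi(y+)F_m(\mathrm dy)$. The two bounds differ only in the treatment of ties.

For $\eps\in(0,1)$, put $f^-_m(y):=\eps^{-1}F_m([y,y+\eps])$ and $f_m^+(y):=\eps^{-1}F_m([y-\eps,y])$. By monotonicity,
\[
\int\Psi f_m^-\le P\le\int\Psi f_m^+,\qquad\text{and}\qquad\int\Psi f_m^\pm=e^{b_k}\int e^{-x}\cJ(x,g_m^\pm)\dd x,
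\]
where $g_m^\pm(y):=e^yf_m^\pm(y)$.

We have $F_m([y,\infty))\le e^{-y}\gamma_m(y)$, so for fixed $\eps$ the $g_m^\pm$ are dominated by a function of finite norm. Also, $\int f_m^\pm\le1$, and the $f_m^\pm$ converge locally uniformly to the corresponding averages of $f$. Apply Theorem \ref{LLT}(iii), and then let $\eps\to0$ with the help of Theorem \ref{LLT}(ii). By Corollary \ref{flux},
\[
\frac P{r_n(k)}\to\frac{1-q}{c_*}\,\Phi_{c_*}(2\omega_*G_{2,c_*})=(1-q)\,\omega_* .\qquad\qed
\]

\subsection{Proof of Theorem \ref{T4}}

Put $k_i:=\lfloor t_in\rfloor$, and mark the individuals of generation $n$ that lie at or below $2\log n+x$. For $|v|=k_1$, let $Y(v):=S(v)-\frac12\log k_1$. The marked subtree of $v$ has the law $\P_{n-k_1,\,Y(v)-\delta_n}$, where
\[
\delta_n:=x+\tfrac12\log\frac n{k_1}+\tfrac32\log\frac n{n-k_1}
\]
converges to a finite limit $\delta$. Let $\pi_n(Y(v))$ be the conditional probability, given $\cF_{k_1}$, that there are marks below $v$ and that their MRCA lives before generation $k_2$. Then
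\[
\P\{\mathsf M_n>2\log n+x\mid\cF_{k_1}\}=\prod_{|v|=k_1}\big(1-\pi_n(Y(v))\big).
\]
We know that $\min_vY(v)\to\infty$ in probability. So it suffices to prove that $\pi_n(y)\le Ce^{-y}$ and that
\begin{equation}\label{goal}
\sum_{|v|=k_1}\pi_n(Y(v))\to c_*\vartheta e^xZ\quad\text{in probability.}
\end{equation}

{\sc Step 1: the upper bound.} For an $A$-scheme, let $\cJ_k$ denote the functional of its first $k$ steps, with $\cJ_0(y,g):=g(y)$. Restart the walk at the first $j$ with $y+S_j-b_j\in[l,l+1]$. By Theorem \ref{LLT}(i) and \eqref{A2}, uniformly in $y$,
\[
\sum_k\cJ_k(y,\one_{[l,l+1]})\le1+C\sum_{k\ge1}\min\{(1+l_+)^2k^{-3/2},\,k^{-1/2}\}\le C(1+l_+).
\]
Hence $\sum_k\cJ_k(y,\bar g)\le C\|\bar g\|$. Now use \eqref{key} with $m=n-k_1$, and sum over $k<k_2-k_1$. In this range $b_k$ is bounded, so $\pi_n(y)\le Ce^{-y}$.

{\sc Step 2: a first moment.} Give to each $v$ of generation $k_1$ a \emph{star}, independently, with probability $\pi^*(Y(v))$, where $\pi^*(y):=1-\exp(-e^{-y})$. The starred individuals are those marked in regime (C) with $\gamma=0$. Let $\phi_m^*$ denote the functions $\phi_m$ of that regime, for which $c(t)=\theta$. By Step 1, $\pi_n\le C\pi^*$.

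Let $m=k_1-j$ with $j$ fixed. For $|v|=m$, put $Y_y(v):=y+S(v)-\frac12\log m$. For a function $F$, define
\[
B_m(y;F):=\E\sum_{|v|=m}F(Y_y(v))\prod_{|v'|=m,\,v'\ne v}\big(1-\pi^*(Y_y(v'))\big).
\]
The quantity $B_m(y;\pi^*)$ is the probability of exactly one star. By \eqref{SH}, it tends to $\theta e^{-y}h_\theta(y)$.

In $B_m(y;\pi_n)$, decompose according to the generation $m+k$ of the MRCA of the marks below $v$, where $0\le k<k_2-k_1$. The $k$th term is $e^{b_{m+k}-y}\cJ(y,g_n)$, with $g_n=e^{\delta_n}\gamma_{n-k_1-k}(\cdot-\delta_n)$, for the scheme
\begin{align*}
\psi_i&=\phi^*_{m-i},& b_i&=\tfrac12\log m-\tfrac12\log_+(m-i)&&(1\le i\le m),\\
\psi_{m+i}&=\phi_{n-k_1-i}(\cdot-\delta_n),& b_{m+i}&=\tfrac12\log m+\tfrac32\log\tfrac{n-k_1}{n-k_1-i}&&(1\le i\le k).
\end{align*}
These are $A$-schemes for a fixed $A$, so each term is $O(1/n)$. If $k\to\infty$, then Theorem \ref{LLT}(iii) applies with $c=\theta$, $c'=c_*e^\delta$ and $g=G_{c'}$. By Corollary \ref{flux} and the definition of $\delta_n$, the $k$th term is then asymptotic to
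\[
e^{-y}h_\theta(y)\,c_*e^x\sqrt n\,r_n(k_1+k),
\]
with $r_n$ as in \eqref{rF}. Summing over $k$, we get $B_m(y;\pi_n)\to e^{-y}h_\theta(y)c_*e^x\vartheta$.

Put $d_n:=\pi_n-(c_*\vartheta e^x/\theta)\pi^*$. We have shown that $|d_n|\le C\pi^*$, and that $B_{k_1-j}(y;d_n)\to0$ locally uniformly in $y$ for each fixed $j$.

{\sc Step 3: a second moment.} With all indices running over generation $k_1$, let
\[
\Xi_n:=\sum_{v\ne v'}d_n(Y(v))\,d_n(Y(v'))\prod_{v''\ne v,v'}\big(1-\pi^*(Y(v''))\big).
\]
Its absolute value is at most a constant times the conditional probability of exactly two stars. In particular, it is bounded.

Split $\E\,\Xi_n$ according to $j=|v\wedge v'|$. By \eqref{ub} for the stars, the terms with $j\ge I$ add up to $O(I^{-1/2})$. For fixed $j$, condition on $\cF_{j+1}$. We obtain a finite sum in which each summand contains two factors $B_{k_1-j-1}(\cdot\,;d_n)$. By Step 2 and bounded convergence, this term tends to $0$. Hence $\E\,\Xi_n\to0$.

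Put $V_n:=\sum_ve^{-Y(v)}$ and $\tilde d_v:=d_n(Y(v))/(1-\pi^*(Y(v)))$. Then
\[
\Xi_n=e^{-V_n}\Big(\Big(\sum_v\tilde d_v\Big)^2-\sum_v\tilde d_v^{\,2}\Big).
\]
In probability, $V_n\to\theta Z$ and $\min_vY(v)\to\infty$. Therefore $\sum_v\tilde d_v^{\,2}\to0$ and $\sum_v|\tilde d_v-d_n(Y(v))|\to0$ in probability. The negative part of the bounded variable $\Xi_n$ thus tends to $0$ in $L^1$. As $\E\,\Xi_n\to0$, so does $\Xi_n$ itself.

It follows that $\sum_vd_n(Y(v))\to0$ in probability. Since $\sum_v\pi^*(Y(v))\to\theta Z$, this is \eqref{goal}. \qed

\section{Appendix}

\subsection{Results on random walks killed at a hard wall}

Let $S$ be a centered nonlattice random walk with variance $\sigma^2\in(0,\infty)$. Put $\tau_x:=\inf\{j\ge0:x+S_j\le0\}$ and $H(x):=-\E S_{\tau_x}$. Then $H=0$ on $(-\infty,0]$, $H(x)\le C(1+x_+)$, and $H(x)\sim x$ as $x\to\infty$. Let $\hat H$ be the same function for the walk $-S$. We use the following facts:
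\begin{gather}
\sqrt k\,\P\{\tau_x>k\}\le C(1+x_+),\qquad\sqrt k\,\P\{\tau_x>k\}\to\theta H(x),\label{A1}\\
\sup_z\P\{S_k\in[z,z+1]\}\le C(k+1)^{-1/2},\label{A2}\\
\sup_{z\in\R,\,0\le\delta\le1}\Big|k\,\P\{x+S_k\in[z,z+\delta),\ \tau_x>k\}-\frac{\delta\theta H(x)}\sigma\,\rho\Big(\frac z{\sigma\sqrt k}\Big)\Big|\to0,\label{A3}\\
L^{-1}\E\sum_{j<\tau_x}\one_{\{x+S_j\le L\}}\to2\sigma^{-2}H(x)\quad(L\to\infty).\label{A4}
\end{gather}
The limits are for fixed $x$, and the left-hand side of \eqref{A4} is at most $C(1+x_+)$ for $L\ge1$.

For \eqref{A1}, which does not require the walk to be nonlattice, see \cite{Koz}. For \eqref{A2} see \cite{Stone}. Relation \eqref{A3} is Caravenna's local limit theorem \cite{Car}, extended to a starting point $x>0$ by splitting the path at its minimum; see also \cite{Don}. It implies that, given $\tau_x>k$, the variable $S_k/(\sigma\sqrt k)$ converges in law to the density $\rho$.

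Relation \eqref{A4} and the accompanying bound follow from the renewal representation of the Green function \cite[Lemma 5.3]{BIM} and the elementary renewal theorem. One also uses that the absolute means of the weak descending and the strict ascending ladder heights have product $\sigma^2/2$ \cite[Chapter XVIII]{Fel}.

\subsection{A wall with two levels}

The following lemma is a variant of \cite[Lemma 2.3]{A}.

\begin{lemma}\label{hard}
Let $k':=\lfloor k/2\rfloor$ and $0\le b=o(\sqrt k)$. Let $f_k$ converge locally uniformly to a continuous function $f$, with $|f_k|\le\bar f$ and $\|\bar f\|<\infty$. Then
\[
k^{3/2}\E\big[f_k(x+S_k-b);\ \tau_x>k',\ x+S_j>b\text{ for }k'\le j\le k\big]\to\frac\theta{\sigma^2}H(x)\int f(y)\hat H(y)\dd y .
\]
The left-hand side is bounded in absolute value by $C(1+x_+)\|\bar f\|$.
\end{lemma}
\begin{proof}
For the bound, apply \eqref{A1} to the first third of the steps and to the reversed last third, and \eqref{A2} to the middle third. Given the bound, it suffices to prove the limit when $f_k=f$ is the indicator of an interval $[y_1,y_2)$ of length at most $1$.

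Put $k'':=k-k'$ and $\hat S_i:=S_{k-i}-S_k$, and condition on $(\hat S_i)_{i\le k''}$. The event now says that $\tau_x>k'$ and that $x+S_{k'}-b-\hat S_{k''}$ belongs to the interval
\[
\big\{y\in[y_1,y_2):\ y+\min_{i\le k''}\hat S_i>0\big\}.
\]
This interval is nonempty with probability $O(k^{-1/2})$. By \eqref{A3}, the probability of the event equals
\[
\frac{\theta H(x)}{\sigma k'}\int_{y_1}^{y_2}\E\Big[\rho\Big(\frac{y+\hat S_{k''}}{\sigma\sqrt{k'}}\Big);\ y+\min_{i\le k''}\hat S_i>0\Big]\dd y+o(k^{-3/2}).
\]
By \eqref{A1} and \eqref{A3} for $-S$, the integrand multiplied by $\sqrt{k''}$ converges boundedly to $\theta\hat H(y)\int\rho^2$. Finally, $\int\rho^2=\sqrt\pi/4$ and $2^{3/2}\theta^2\sqrt\pi/(4\sigma)=\theta/\sigma^2$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{A} E. A\"{\i}d\'ekon, Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41 (2013).
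\bibitem{AS} E. A\"{\i}d\'ekon and Z. Shi, The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} 42 (2014).
\bibitem{ABK} L.-P. Arguin, A. Bovier and N. Kistler, Genealogy of extremal particles of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{BRV} J. Barral, R. Rhodes and V. Vargas, Limiting laws of supercritical branching random walks. \emph{C. R. Math. Acad. Sci. Paris} 350 (2012).
\bibitem{BW} G. Baverez and M. D. Wong, Fusion asymptotics for Liouville correlation functions. Preprint (2018).
\bibitem{BS} E. Bolthausen and A.-S. Sznitman, On Ruelle's probability cascades and an abstract cavity method. \emph{Comm. Math. Phys.} 197 (1998).
\bibitem{BIM} D. Buraczewski, A. Iksanov and B. Mallein, On the derivative martingale in a branching random walk. \emph{Ann. Probab.} 49 (2021); arXiv:2002.05215.
\bibitem{CRSL} X. Cao, A. Rosso, R. Santachiara and P. Le Doussal, Liouville field theory and log-correlated random energy models. \emph{Phys. Rev. Lett.} 118 (2017).
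\bibitem{Car} F. Caravenna, A local limit theorem for random walks conditioned to stay positive. \emph{Probab. Theory Related Fields} 133 (2005).
\bibitem{CP} L. Chataignier and M. Pain, Asymptotics of the overlap distribution of branching Brownian motion at high temperature. Preprint (2024).
\bibitem{CR} B. Chauvin and A. Rouault, Boltzmann--Gibbs weights in the branching random walk. In \emph{Classical and Modern Branching Processes}, Springer, 1997.
\bibitem{Chen} X. Chen, A necessary and sufficient condition for the nontrivial limit of the derivative martingale in a branching random walk. \emph{Adv. in Appl. Probab.} 47 (2015).
\bibitem{DM} B. Derrida and P. Mottishaw, On the genealogy of branching random walks and of directed polymers. \emph{EPL} 115 (2016), 40005.
\bibitem{DS} B. Derrida and H. Spohn, Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51 (1988).
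\bibitem{Don} R. A. Doney, Local behaviour of first passage probabilities. \emph{Probab. Theory Related Fields} 152 (2012).
\bibitem{DL} R. Durrett and T. M. Liggett, Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete} 64 (1983).
\bibitem{Fel} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed. Wiley, 1971.
\bibitem{Koz} M. V. Kozlov, On the asymptotic behavior of the probability of non-extinction for critical branching processes in a random environment. \emph{Theory Probab. Appl.} 21 (1976).
\bibitem{LMM} A. D. Le, A. H. Mueller and S. Munier, Analytical asymptotics for hard diffraction. \emph{Phys. Rev. D} 104 (2021).
\bibitem{Mad16} T. Madaule, First order transition for the branching random walk at the critical parameter. \emph{Stochastic Process. Appl.} 126 (2016).
\bibitem{Mad17} T. Madaule, Convergence in law for the branching random walk seen from its tip. \emph{J. Theoret. Probab.} 30 (2017).
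\bibitem{MP} P. Maillard and M. Pain, 1-stable fluctuations in branching Brownian motion at critical temperature I: the derivative martingale. \emph{Ann. Probab.} 47 (2019).
\bibitem{Mal16} B. Mallein, Asymptotic of the maximal displacement in a branching random walk. \emph{Grad. J. Math.} 1 (2016).
\bibitem{Mal18} B. Mallein, Genealogy of the extremal process of the branching random walk. \emph{ALEA} 15 (2018).
\bibitem{MM} A. H. Mueller and S. Munier, Diffractive electron-nucleus scattering and ancestry in branching random walks. \emph{Phys. Rev. Lett.} 121 (2018).
\bibitem{Pain} M. Pain, The near-critical Gibbs measure of the branching random walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018).
\bibitem{PP} R. Pemantle and Y. Peres, Critical random walk in random environment on trees. \emph{Ann. Probab.} 23 (1995).
\bibitem{Shi} Z. Shi, \emph{Branching Random Walks}. Lecture Notes in Math. 2151, Springer, 2015.
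\bibitem{Stone} C. Stone, A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} 36 (1965).
\end{thebibliography}

\end{document}
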